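# Lower bounds for sparse constraint satisfaction via network coding: Replication vs. coding at the variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** A binary constraint satisfaction problem (CSP) with $K$ constraints and domain size $N$ can be solved in time $N^{O(K)}$. Marx showed that the Exponential Time Hypothesis (ETH) rules out time $f(K)N^{o(K/\log K)}$. Whether the logarithm can be reduced has been a long-standing question, and many other lower bounds inherit it.

We treat a reduction to sparse CSP as a storage problem on a network, in which the variables hold either copies or coded versions of the data. Using information measures, we show that the logarithm is unavoidable for the underlying storage problem when all atoms are nonnegative, which is the case of replication. We then construct a coded placement that is cheaper by a power of the logarithm. As a result, ETH rules out time $f(K)N^{o(K/(\log K)^{1-\kappa})}$ with $\kappa=5\cdot10^{-6}$, even on constraint graphs of maximum degree three.

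**Index Terms:** Constraint satisfaction, Exponential Time Hypothesis, information measures, network coding.

## I. Introduction

A binary CSP has variables with domains of size at most $N$, and constraints that each restrict a pair of variables. These pairs form the constraint graph. Marx [2] proved that, under ETH, instances with $K$ constraints cannot be solved in time $f(K)N^{o(K/\log K)}$. His theorem is a standard starting point for lower bounds in parameterized complexity; see [5], [6]. He also conjectured that the logarithm can be removed [2], [3, Conjecture 1.3]. To our knowledge, even an algorithm with exponent $O(K/\log K)$ had not been excluded.

The logarithm is a storage cost. A reduction from 3SAT divides the formula among $k$ groups, and every two groups share some bits. These bits form a $k\times k$ array. One side holds its rows, the other holds its columns, and a graph of bounded degree must certify that the two sides agree. The less the variables store in total, the stronger the lower bound.

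Huang, Ramamoorthy and Médard [1] studied storage costs of this kind for mirror sites. We state our cost comparison in terms of their two regimes.

(i) *Subset case:* every variable holds uncoded pieces of the data.

(ii) *Coded case:* variables may hold functions of the pieces.

They write the storage cost in terms of the atoms of the information measure, which we follow in Theorem 2. Subset placements correspond to nonnegative atoms, so any advantage of coding must come from negative ones. The smallest example consists of two independent bits and their sum, whose common atom has measure $-1$. The reductions in [2], [5], [6] copy bits along paths and belong to case (i). We show that case (ii) is strictly more powerful.

### A. Main Contributions

*1) Formulation through information measures and matrix flows.* Certifying the array with nonnegative atoms requires storing $\Omega(k^2\log k)$ symbols (Theorem 2). For the coded case we give a finite flow problem in which flows are matrices and their cost is measured by rank. Its diagonal solutions are subset placements.

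*2) Cost comparison.* We exhibit a flow that is cheaper than every diagonal one (Lemma 3). Applied recursively, it certifies the array with $O(k^2(\log k)^{1-\kappa})$ stored symbols.

*3) An improved lower bound.* Our main result is the following.

**Theorem 1.** *Let $\kappa=5\cdot10^{-6}$ and assume ETH. There is $\alpha>0$ such that for every sufficiently large $K$ there is a graph $G_K$, with $K$ edges and maximum degree at most three, on which binary CSP cannot be solved in time*
$$O\!\left(N^{\alpha K/(\log K)^{1-\kappa}}\right).$$

This rules out exponent $O(K/\log K)$. It does not prove Marx's conjecture: the logarithm is reduced rather than removed, and only for a particular family of graphs.

Section II reviews earlier work and Section III fixes notation. Section IV formulates the two cases and Section V compares them. Section VI proves Theorem 1, and Section VII lists open questions. Logarithms are to base 2.

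## II. Background and Related Work

### A. Lower bounds for sparse CSP and coding in networks

Marx's bound [2] holds for every recursively enumerable class of graphs of unbounded treewidth, with treewidth in place of $K$. A version for individual graphs appears in [7]. Shorter proofs for sparse graphs, with the same exponent, use routing in expanders [5] and in Beneš networks [6]. Alon and Marx [4] showed that the embedding method cannot avoid the logarithm. Theorem 2 is an information-theoretic form of that obstruction. Lanzinger, Merkl and Suciu [8] recently separated graph widths defined by nonnegative atoms from those defined by linear codes, and asked how such widths relate to hardness reductions.

Adler et al. [9] connected array transposition with the value of coding in undirected networks. Braverman, Garg and Schvartzman [10] showed that any advantage of coding in such networks can be amplified to a power of a logarithm.

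Our construction is modelled on the finite network in OpenAI's preprint on integer multiplication [11]. The following ideas come from there:

- data and addresses over fields of different characteristic;
- triples that meet in one point;
- auxiliary wires that carry data of their own;
- a swap made of three shears;
- a recursion governed by ranks.

We cite [11] from memory and rely on none of its statements. Playing two characteristics against each other is also central to the index codes of Lubetzky and Stav [12].

What we add is the flow formulation, the short construction it permits, and the application to CSP. The formulation uses the fact that a CSP only checks equations, so its operations need no order of evaluation. A similar bilinear certificate occurs in the quantum adversary bound [13].

### B. Information measures

For finite random variables $(X_v)_{v\in V}$ there is a unique real function $\mu$ on the nonempty subsets of $V$, called *atoms*, such that
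$$H(X_U)=\sum_{A:\,A\cap U\ne\emptyset}\mu(A)\qquad\text{for all }U\subseteq V.$$
This is Yeung's I-measure [14]. It follows that $I(X_U;X_{U'}\mid X_Z)$ is the sum of $\mu(A)$ over the atoms that meet $U$ and $U'$ and avoid $Z$. The total storage is
$$\sum_{v}H(X_v)=\sum_A |A|\,\mu(A).\tag{1}$$
By [1, Theorem 1], $\mu\ge0$ whenever each $X_v$ is a subset of a collection of independent pieces. Conversely, every nonnegative $\mu$ arises from such a placement.

## III. Preliminaries

An *alphabet* $\Sigma$ is a finite vector space over $\mathbb F_2$. A *network* consists of *registers*, each holding a fixed number of symbols, and *checks*. A check is a homogeneous system of linear equations, with coefficients in $\mathbb F_2$, in the entries of some registers. The number of these registers is its *arity*. A network *enforces* a relation on designated registers if, for every alphabet, the restrictions of its solutions to these registers are exactly the tuples of the relation.

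**Lemma 1.** *Consider $c$ checks of arity at most $\Lambda$ on registers of at most $B$ bits. Here the checks may be arbitrary predicates, and every register occurs in some check. The solutions correspond bijectively to those of a binary CSP with maximum degree at most three, at most $3\Lambda c$ constraints, and domain size at most $2^{\Lambda B}$. Its graph depends only on which registers occur in which checks.*

*Proof.* Create two variables for each occurrence of a register in a check. The first ranges over the satisfying tuples of the check and the second over the values of the register. Constrain the two to agree. For each check, join its variables of the first kind by a path of equality constraints. Do the same for the variables of the second kind that belong to each register. ∎

Addresses will be vectors over $\mathbb F_5$. A *$d$-array* $x$ consists of $5^d$ registers $x(a)$, $a\in\mathbb F_5^d$, each with entries $x(a,o)$, $o\in\mathbb F_5^d$. For $M\in\mathbb F_5^{d\times d}$ define
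$$(\sigma_Mx)(a,o)=x(a+Mo,\,o).$$
The map $\sigma_M$ is $\mathbb F_2$-linear, and $\sigma_M\sigma_{M'}=\sigma_{M+M'}$.

We call the relation $y=\sigma_Ix$ a *$d$-exchange*. In it, each register of $y$ contains exactly one entry of each register of $x$. Thus, up to the order of entries, $x$ and $y$ hold the rows and the columns of a $k\times k$ array, where $k=5^d$.

**Lemma 2.** *Let $M$ have rank $r$. After renaming registers and reordering the entries within registers, the relation $y=\sigma_Mx$ becomes $y=\sigma_{I_r\oplus0}\,x$. This is a system of $5^{d-r}$ disjoint $r$-exchanges over the alphabet $\Sigma^{5^{d-r}}$.*

*Proof.* Write $M=A(I_r\oplus0)B$ with $A$ and $B$ invertible. Put $x'(a,o)=x(Aa,B^{-1}o)$ and define $y'$ in the same way. The relation becomes $y'=\sigma_{I_r\oplus0}\,x'$. Now fix the last $d-r$ coordinates of $a$, and group the entries that share the first $r$ coordinates of $o$ into one symbol. ∎

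## IV. Problem Formulation

### A. Subset case

Let $X_v$ be the value of variable $v$ in a uniformly random solution of a binary CSP. We say that the CSP *certifies a $k\times k$ array* if $2k$ of the $X_v$ are the rows and the columns of a uniformly random array of $b$-bit symbols.

**Theorem 2.** *Suppose that a binary CSP of maximum degree at most three certifies a $k\times k$ array, $k\ge 8$, and that all its atoms are nonnegative. Then*
$$\sum_vH(X_v)\ge \tfrac12\,b\,k^2(\log k-3).$$

*Proof.* Suppose that $A$ splits into nonempty parts $A_1,A_2$ with no constraint between them. Given the values outside $A$, the solutions form a product set, so $I(X_{A_1};X_{A_2}\mid X_{V\setminus A})=0$. This is a sum of nonnegative atoms, one of which is $\mu(A)$. Hence every atom of positive measure is connected. (This is a special case of [15].)

Distinct rows are independent, and so are distinct columns. Therefore an atom of positive measure contains at most one row variable and at most one column variable. For a row variable $r$ and a column variable $c$, the atoms containing both have total measure $I(X_r;X_c)=b$. By (1),
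$$\sum_vH(X_v)\ge b\sum_{r,c}\operatorname{dist}(r,c).$$
Fewer than $2^{D+2}$ vertices lie within distance $D$ of $r$. Taking $D=\lfloor\log k\rfloor-3$ shows that at least half of the pairs are at distance more than $\log k-3$. ∎

### B. Coded case

Fix $m\ge2$. A *position* is a matrix in $\mathbb F_5^{m\times m}$, and the distance between positions $X$ and $Y$ is $\operatorname{rk}(X-Y)$. We are given $W$ *demands* $(s_j,t_j)$, which are pairs of positions at distance $m$. Let $\varepsilon_1,\dots,\varepsilon_W$ be the unit vectors of $\mathbb F_2^W$.

A *chain* is a function from positions to $W\times W$ matrices over $\mathbb F_2$. For such a matrix $\Phi$, the *term* $\Phi[X,Y]$ is the chain $\Phi\delta_X+\Phi\delta_Y$. In characteristic two,
$$\Phi[X,Y]+\Phi[Y,Z]=\Phi[X,Z].\tag{2}$$
A *flow* is a finite list of terms, and it *realizes* their sum. The *cost* of a term is $\operatorname{rk}\Phi\cdot\operatorname{rk}(X-Y)$, where each rank is taken over its own field. The problem CODED-FLOW is:

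$$\text{minimize}\quad\sum_e\operatorname{rk}\Phi_e\cdot\operatorname{rk}(X_e-Y_e)$$
$$\text{subject to}\quad\sum_e\Phi_e[X_e,Y_e]=\sum_{j=1}^W\varepsilon_j\varepsilon_j^{\mathsf T}[s_j,t_j].\tag{3}$$

The problem SUBSET-FLOW also requires every $\Phi_e$ to be diagonal, so that each term carries a subset of the messages. Its optimum is $mW$. Indeed, the terms that carry message $j$ form a multigraph whose only vertices of odd degree are $s_j$ and $t_j$. They therefore contain a path between these positions, of length at least $m$. The right side of (3) attains this bound.

### C. From a flow to a network

**Theorem 3.** *Suppose that a solution of (3) has cost $L<m^\tau W$, where $0<\tau<1$. Then for every $d\ge1$ a $d$-exchange is enforced by a network with $O(5^dd^\tau)$ checks of bounded arity, in which every register has $5^d$ entries.*

*Proof.* Write each $\Phi_e$ and each $Y_e-X_e$ as a sum of matrices of rank one. By (2), we may assume that the flow has exactly $L$ terms $\alpha_e\beta_e^{\mathsf T}[X_e,Y_e]$, each with $\operatorname{rk}(Y_e-X_e)=1$.

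We construct a network for $W$ disjoint $d$-exchanges by induction on $d$. Let $c(d)$ be its number of checks, and let $d_0\ge m$ be a constant chosen below. For $d<d_0$, use one check of arity $5^d+1$ for each output register.

For $d\ge d_0$, write $d=md'+d''$ with $0\le d''<m$. For a position $X$ put $\hat X=(X\otimes I_{d'})\oplus0_{d''}$. We introduce the following $d$-arrays $w$, each with a position $X_w$ and two vectors $\alpha_w,\beta_w\in\mathbb F_2^W$.

- For each term $e$ there are arrays $u_e$ at $X_e$ and $v_e$ at $Y_e$. Both have the vectors $\alpha_e,\beta_e$.
- For each demand $j$ there are arrays $x_j$ at $s_j$ and $y_j$ at $t_j$. Both have the vectors $\varepsilon_j,\varepsilon_j$.

Equation (3) says that
$$\sum_{w:\,X_w=X}\alpha_w\beta_w^{\mathsf T}=0\qquad\text{for every position }X.\tag{4}$$
We impose the conditions
$$v_e=\sigma_{\hat Y_e-\hat X_e}\,u_e\qquad\text{for all }e,\tag{5}$$
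$$\sum_{w:\,X_w=X}\alpha_w\,w(a,o)=0\ \text{ in }\Sigma^W\qquad\text{for all }X,a,o.\tag{6}$$

**Claim 1.** *Conditions (5) and (6) enforce the relations $y_j=\sigma_{\hat t_j-\hat s_j}\,x_j$ for $j=1,\dots,W$.*

To prove the claim, first suppose that these relations hold. Put $\xi_j=\sigma_{-\hat s_j}x_j$, and give every array the value
$$w=\sigma_{\hat X_w}\sum_j(\beta_w)_j\,\xi_j.$$
This agrees with the given $x_j$ and $y_j$. It satisfies (5) by construction and (6) by (4).

Conversely, suppose that (5) and (6) hold. Apply $\sigma_{-\hat X}$ to the equations at $X$ and sum over all positions. This gives $\sum_w\alpha_w\,\sigma_{-\hat X_w}w=0$. By (5), the contributions of $u_e$ and $v_e$ are equal, so they cancel. Coordinate $j$ of what remains is $\sigma_{-\hat s_j}x_j+\sigma_{-\hat t_j}y_j=0$. This proves the claim.

Each $\hat t_j-\hat s_j$ has rank $md'$. By Lemma 2, after renaming, the relations in the claim read $y_j=\sigma_{I_{md'}\oplus0}\,x_j$. Add arrays $y'_j=\sigma_{0\oplus I_{d''}}\,y_j$, using $5^d$ checks of arity $5^{d''}+1$ for each $j$. Then $y'_j=\sigma_Ix_j$, as required.

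It remains to implement (5) and (6). For (6) we use one check for each occupied position $X$ and each address $a$. These are $O(5^d)$ checks of arity at most $2L+2W$.

Each matrix $\hat Y_e-\hat X_e$ has rank $d'$. By Lemma 2, condition (5) consists of $L5^{d-d'}$ disjoint $d'$-exchanges over $\Sigma^{5^{d-d'}}$. Divide them into batches of $W$, filling the last batch with dummy arrays, and apply the induction hypothesis to each batch. The new registers again have $5^d$ entries over $\Sigma$. All arities are at most $\max(2L+2W,\,5^{d_0}+1)$.

For a constant $C_0$ we obtain
$$\frac{c(d)}{5^d}\le\Big(\frac LW+5^{d'-d}\Big)\frac{c(d')}{5^{d'}}+C_0.$$
Choose $\theta<1$ and $d_0$ so that the factor in parentheses is at most $\theta m^\tau$ for all $d\ge d_0$. Since $md'\le d$, induction gives $c(d)\le C_15^dd^\tau$ for any $C_1\ge C_0/(1-\theta)$ that also covers $d<d_0$. ∎

## V. Cost Comparison Between the Two Cases

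Throughout this section $h=15$ and $m=3h-2=43$.

### A. A family of projections

Let $S,T$ range over the $\nu=455$ three-element subsets of $\{1,\dots,h\}$. Let $\Gamma$ be the set of ordered pairs $(S,T)$ with $|S\cap T|=1$. Then $|\Gamma|=3\binom{12}{2}\nu=198\nu$.

Over $\mathbb F_2$, put $C_{ST}=|S\cap T|\bmod2$. This is the Gram matrix of the indicator vectors, so $\operatorname{rk}C\le h$. Its nonzero entries are exactly those on the diagonal and those in $\Gamma$.

Over $\mathbb F_5$, let $a_S\in\mathbb F_5^h$ be the indicator vector of $S$, and let $b_S=a_S+3\cdot\mathbf 1$. Then
$$b_S^{\mathsf T}a_T=|S\cap T|+9=|S\cap T|-1.$$
Hence $P_S=3a_Sb_S^{\mathsf T}$ is an idempotent of rank one, and $P_SP_T=P_TP_S=0$ for $(S,T)\in\Gamma$.

We pad $P_S$ with zeros to size $m\times m$ and put $Q=I_h\oplus0$. Then
$$\operatorname{rk}(Q-P_S)=h-1,\qquad \operatorname{rk}(Q-P_S-P_T)=h-2\quad\text{for }(S,T)\in\Gamma.\tag{7}$$

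### B. Sharing the cost of short terms

The chain below contains, for each $S$, two long parallel terms and a short term that joins them. The $\nu$ short terms would cost $\nu$ if paid for separately. The next claim obtains all of them for $h^2$, provided that some auxiliary demands are served alongside at their usual cost.

**Claim 2.** *For any vectors $\alpha_S,\alpha'_S,\beta_S,\beta'_S,z_{ST}\in\mathbb F_2^W$, the chain*
$$\sum_S\Big(\alpha_S\beta_S'^{\mathsf T}[P_S,Q]+\alpha'_S\beta_S^{\mathsf T}[0,Q-P_S]+\alpha_S\beta_S^{\mathsf T}[0,P_S]\Big)+\sum_{(S,T)\in\Gamma}z_{ST}z_{ST}^{\mathsf T}[0,I]\tag{8}$$
*is realized by a flow of cost at most $2\nu(h-1)+h^2+m|\Gamma|$. The same holds if all coefficient matrices are transposed.*

*Proof.* Call a term *absorbable* if, for some $S$ and some vector $\eta$, it has the form
$$\alpha_S\eta^{\mathsf T}[P_S,Q]\qquad\text{or}\qquad\eta\beta_S^{\mathsf T}[0,Q-P_S].$$
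Any sum of absorbable terms can be collected into one term of each form for each $S$. By (7), it is therefore realized at cost at most $2\nu(h-1)$. Write $\equiv$ for equality up to such sums. By (2),
$$\alpha_S\beta_S^{\mathsf T}[0,P_S]\equiv\alpha_S\beta_S^{\mathsf T}[0,Q],\qquad
\alpha_S\beta_T^{\mathsf T}[P_S,Q-P_T]\equiv\alpha_S\beta_T^{\mathsf T}[0,Q].\tag{9}$$

For each $(S,T)\in\Gamma$, with $z=z_{ST}$, take the four terms
$$z(z+\beta_T)^{\mathsf T}[0,P_S],\qquad(z+\alpha_S)(z+\beta_T)^{\mathsf T}[P_S,Q-P_T],$$
$$(z+\alpha_S)z^{\mathsf T}[Q-P_T,Q],\qquad zz^{\mathsf T}[Q,I].$$
By (7) they cost at most $1+(h-2)+1+(m-h)=m$. Expanding the products and applying (2), their sum is
$$zz^{\mathsf T}[0,I]+z\beta_T^{\mathsf T}[0,Q-P_T]+\alpha_Sz^{\mathsf T}[P_S,Q]+\alpha_S\beta_T^{\mathsf T}[P_S,Q-P_T].$$
The two middle terms are absorbable. By (9), the sum is $\equiv zz^{\mathsf T}[0,I]+\alpha_S\beta_T^{\mathsf T}[0,Q]$.

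Next take the single term
$$\Big(\sum_{S,T}C_{ST}\,\alpha_S\beta_T^{\mathsf T}\Big)[0,Q].$$
Its coefficient has rank at most $\operatorname{rk}C\le h$, so it costs at most $h^2$. The summands with $S\ne T$ cancel the terms $\alpha_S\beta_T^{\mathsf T}[0,Q]$ produced above. The flow chosen so far therefore realizes a chain
$$\equiv\sum_{(S,T)\in\Gamma}z_{ST}z_{ST}^{\mathsf T}[0,I]+\sum_S\alpha_S\beta_S^{\mathsf T}[0,Q].$$
By (9), this differs from (8) by a sum of absorbable terms. Adding that sum completes the flow. Transposing all coefficients preserves costs, which gives the last assertion. ∎

### C. Two demands in three stages

Split the coordinates of $\mathbb F_5^m$ into blocks of sizes $1,h-1,h-1,h-1$. Let $P,J_1,J_2,J_3$ be the corresponding coordinate projections. Put $O_1=0$ and $O_{\ell+1}=O_\ell+J_\ell$, so that $O_4=I-P$.

For $\ell=1,2,3$, *stage $\ell$* is the chain
$$U_\ell\,[O_\ell+P,\;O_{\ell+1}+P]+V_\ell\,[O_\ell,\;O_{\ell+1}]+R_\ell\,[O_\ell,\;O_\ell+P].$$
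Its coefficients are given in Table I in terms of two vectors $p,q\in\mathbb F_2^W$.

**Table I. Coefficients of the three stages**

| $\ell$ | $U_\ell$ | $V_\ell$ | $R_\ell$ |
|---|---|---|---|
| 1 | $p(p+q)^{\mathsf T}$ | $(p+q)q^{\mathsf T}$ | $pq^{\mathsf T}$ |
| 2 | $q(p+q)^{\mathsf T}$ | $(p+q)p^{\mathsf T}$ | $(p+q)(p+q)^{\mathsf T}$ |
| 3 | $qq^{\mathsf T}$ | $pp^{\mathsf T}$ | $qp^{\mathsf T}$ |

**Claim 3.** *The three stages sum to $pp^{\mathsf T}[P,I-P]+qq^{\mathsf T}[0,I]$. The coefficients $(U_\ell,V_\ell,R_\ell)$ have the form $(\alpha\beta'^{\mathsf T},\alpha'\beta^{\mathsf T},\alpha\beta^{\mathsf T})$ for $\ell=1,3$. Their transposes have this form for $\ell=2$.*

*Proof.* For $\ell=2,3$ the table gives
$$R_\ell=U_{\ell-1}+U_\ell=V_{\ell-1}+V_\ell,$$
so the sum vanishes at $O_\ell+P$ and at $O_\ell$. At $P$ its value is $U_1+R_1=pp^{\mathsf T}$, and at $0$ it is $V_1+R_1=qq^{\mathsf T}$. At $I$ it is $U_3=qq^{\mathsf T}$, and at $I-P$ it is $V_3=pp^{\mathsf T}$.

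For the second assertion, take $(\alpha,\beta)=(p,q)$, $(p+q,p+q)$ and $(q,p)$ for $\ell=1,2,3$, respectively. ∎

Both demands in Claim 3 have distance $m$, since $I-2P$ is invertible over $\mathbb F_5$. The six long terms cost $6(h-1)=2m-2$. We therefore gain whenever the three short terms can be obtained for less than $2$ on average.

### D. The gap

**Lemma 3.** *For $m=43$ there is an instance of CODED-FLOW that has a solution of cost $L<m^{1-\kappa}W$.*

*Proof.* Let $\mathcal G$ be the finite group of maps $X\mapsto AXA^{-1}+Z$ on positions, with $A$ invertible. These maps preserve distances, so they act on flows without changing costs.

Each of $(P,J_\ell)$ and $(P_S,Q-P_S)$ is a pair of idempotents of ranks $1$ and $h-1$ whose products in both orders vanish. Any two such pairs are simultaneously conjugate. Hence, for every $\ell$ and $S$, some $\gamma_{\ell,S}\in\mathcal G$ maps
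$$(O_\ell,\;O_\ell+P,\;O_{\ell+1},\;O_{\ell+1}+P)\quad\text{to}\quad(0,\;P_S,\;Q-P_S,\;Q).$$

We create two kinds of demands.

- For each $g\in\mathcal G$ and each $S$, take the demands $(g(P),g(I-P))$ and $(g(0),g(I))$. Let $p$ and $q$ be their unit vectors. By Claim 3, their contribution to the right side of (3) is the sum of the images under $g$ of three stages. Call these the stages of $(g,S)$.
- For each $\ell\in\{1,2,3\}$, $g\in\mathcal G$ and $(S,T)\in\Gamma$, take an auxiliary demand $(g(0),g(I))$.

Thus $W=|\mathcal G|\,(2\nu+3|\Gamma|)$.

Fix $\ell$ and $g$. Consider stage $\ell$ of $(g\gamma_{\ell,S},S)$ for all $S$, together with the auxiliary demands indexed by $\ell$ and $g$. By Claim 3, their sum is the image under $g$ of a chain of the form (8) or of its transpose. Here the $z_{ST}$ are the unit vectors of the auxiliary demands.

As $\ell$ and $g$ vary, every stage and every auxiliary demand is used exactly once. Claim 2 therefore gives a solution of (3) with
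$$L\le3|\mathcal G|\big(2\nu(h-1)+h^2+m|\Gamma|\big).$$
Since $m=3h-2$,
$$mW-L\ge|\mathcal G|\,(2\nu-3h^2)=235\,|\mathcal G|.$$
Finally, $W=455\cdot596\,|\mathcal G|$ and $\ln43<4$, so
$$\frac{L}{mW}\le1-\frac{235}{43\cdot455\cdot596}<1-2\cdot10^{-5}<1-\kappa\ln m\le m^{-\kappa}.\qquad∎$$

Lemma 3 and Theorem 3 give a network for a $d$-exchange with $O(k(\log k)^{1-\kappa})$ checks, where $k=5^d$. Its solutions form a vector space, so a uniform solution induces a uniform array. By Lemma 1, we obtain a CSP of maximum degree at most three that certifies a $k\times k$ array with
$$\sum_vH(X_v)=O\big(b\,k^2(\log k)^{1-\kappa}\big).$$
Comparing with Theorem 2, coding gains a factor $\Omega((\log k)^\kappa)$. In particular, this CSP has negative atoms when $k$ is large.

## VI. Hardness Results

We use the following standard consequence of ETH, obtained from the sparsification lemma [16] by splitting variables into copies. There is $\delta>0$ such that no $O(2^{\delta n})$-time algorithm decides 3SAT on formulas with at most $n$ variables, at most $n$ clauses, and at most three occurrences of each variable.

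*Proof of Theorem 1.* Put $\tau=1-\kappa$. Fix $d\ge 1$, let $k=5^d$, and consider such a formula with $n\ge k^2$.

Divide the variables into $k$ groups of size at most $\lceil n/k\rceil$, indexed by $\mathbb F_5^d$. Do the same with the clauses. Form a bipartite multigraph between variable groups and clause groups, with one edge for each occurrence of a variable. Its maximum degree is at most $kb$, where
$$b=\big\lceil3\lceil n/k\rceil/k\big\rceil,\qquad kb\le5n/k.$$
By König's theorem, we can find in polynomial time a proper edge coloring with colors $(l,i)\in\mathbb F_5^d\times\{1,\dots,b\}$.

Take $\Sigma=\mathbb F_2^b$ and two disjoint networks, from Theorem 3 and Lemma 3, that enforce $y=\sigma_Ix$ and $z=\sigma_Iy'$. Consider an occurrence of color $(l,i)$ that joins variable group $a$ to clause group $a'$. Assign to it two bits:

- bit $i$ of the entry shared by $x(a)$ and $y(l)$;
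- bit $i$ of the entry shared by $y'(l)$ and $z(a')$.

Because the coloring is proper, no bit is assigned twice. Now add the following $3k$ checks.

1. On each $x(a)$: bits assigned to occurrences of the same variable are equal.
2. On each pair $y(l),y'(l)$: the two bits of every occurrence whose color has first component $l$ are equal.
3. On each $z(a')$: the assigned bits, read as values of the variables, satisfy the clauses of group $a'$.

A satisfying assignment of the formula gives a solution, with the unassigned bits of $x$ and $y'$ set to zero. Conversely, in any solution all bits assigned to a variable are equal, and their values satisfy every clause.

Lemma 1 converts this system into an equivalent binary CSP. Its graph has maximum degree at most three, depends only on $d$, and has at most $c\,k\,d^\tau$ edges. Its domain size is $N\le2^{5\Lambda n/k}$. Here $c\ge1$ and $\Lambda$ are absolute constants. For fixed $d$, the instance can be built in time $n^{O(1)}2^{O(n/k)}$, with an absolute constant in the exponent.

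Given $K$, choose the largest $d$ with $c\,5^dd^\tau\le K$. Let $G_K$ be the graph above, padded to $K$ edges by disjoint edges that carry trivial constraints. Since $d\le\log K$, the maximality of $d$ gives
$$K<c\,5^{d+1}(d+1)^\tau\le10\,c\,k\,(\log K)^\tau.$$

Put $\alpha=\delta/(100c\Lambda)$. An algorithm for $G_K$ with running time $O(N^{\alpha K/(\log K)^\tau})$ would solve our instance in time
$$O\big(2^{(5\Lambda n/k)\cdot10\alpha ck}\big)=O(2^{\delta n/2}).$$
For large $K$, the construction also takes time $O(2^{\delta n/2})$. This contradicts the choice of $\delta$. ∎

**Corollary 1.** *Assume ETH and let $f$ be any function.*

*(a) Binary CSP with $K$ constraints cannot be solved in time $f(K)N^{o(K/(\log K)^{1-\kappa})}$.*

*(b) The same holds for Partitioned Subgraph Isomorphism with a pattern of $K$ edges and maximum degree at most three, and a host graph with $N$ vertices.*

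*(c) Binary CSP on graphs $G$ of maximum degree at most three and treewidth $t$ cannot be solved in time $f(G)N^{O(t/\log t)}$.*

*Proof.* For (a), apply Theorem 1 to one sufficiently large $K$. For (b), use $G_K$ as the pattern. The host has one vertex for each pair of a variable and a value, and one edge for each allowed pair of values. For (c), note that $G_K$ has at most $2K$ vertices. Hence $t/\log t=O(K/\log K)$, which is $o(K/(\log K)^{1-\kappa})$. ∎

The improvement passes to every problem that has a reduction from (a) or (b) running in time $f(K)N^{O(1)}$ and producing a parameter $O(K)$.

## VII. Conclusions and Future Work

We viewed reductions to sparse CSP as storage schemes. Placements with nonnegative atoms pay a factor $\log k$ to certify a $k\times k$ array, while a coded placement pays $O((\log k)^{1-\kappa})$. This improves the ETH lower bound for binary CSP by an unbounded factor in the exponent.

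We have not optimized $\kappa$. By Theorem 3, any finite flow of cost less than $m^\tau W$ yields the exponent $K/(\log K)^\tau$. It would be interesting to know whether every $\tau>0$ is attainable.

Any such flow must use two characteristics. If the positions were matrices over $\mathbb F_2$, applying $\Phi[X,Y]\mapsto\Phi\otimes(X+Y)$ to (3) and comparing ranks would give $L\ge mW$.

Removing the logarithm altogether remains open, as does extending the improvement to every class of graphs of unbounded treewidth.
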